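\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf{A}}\newcommand{\Q}{\mathbf{Q}}\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}\newcommand{\bF}{\mathbf{F}}\newcommand{\bw}{\mathbf{w}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}\newcommand{\cN}{\mathcal{N}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\diag}{diag}
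\DeclareMathOperator{\Kl}{Kl}\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title[Base change to arbitrary number fields]{Base change to arbitrary number fields for symmetric powers of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\pi$ come from a non-CM Hilbert eigenform of regular algebraic weight over a totally real field $F$. We show that every symmetric power of $\pi$ has a cuspidal base change to every finite extension $K/F$, compatible with the local Langlands correspondence at all places. There is no condition on the signature of $K$ or on the Galois group.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a totally real field $F$. Our aim is the following result.

\begin{theorem}\label{main}
Let $\pi$ be a non-CM, regular algebraic, cuspidal automorphic representation of $\GL_2(\A_F)$, let $K/F$ be any finite extension, and let $n\geq1$. Then there is a regular algebraic, cuspidal automorphic representation $\Pi$ of $\GL_n(\A_K)$ such that
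\[ \rec_{K_w}(\Pi_w)\cong \Sym^{n-1}\rec_{F_v}(\pi_v)|_{W_{K_w}} \]
for every place $w$ of $K$, where $v$ is the place of $F$ below $w$.
\end{theorem}

For example, all symmetric powers of a modular non-CM elliptic curve over $F$ are automorphic over every number field containing $F$.

Clozel, Newton and Thorne \cite{CNT} prove Theorem \ref{main} when $F=\Q$ and $K$ is totally real; in that setting the case $n=2$ is due to Dieulefait \cite{Die15}. The case $K=F$ is a theorem of Newton and Thorne \cite{NT}. Either result can be followed by a soluble base change \cite{AC89}. For $F\neq\Q$, Dieulefait and Guill\'an-Rial \cite{DG} obtain non-soluble base change with $n=2$ over five real quadratic fields, for forms of odd level and trivial character and for $K/F$ totally real and Galois. These works use automorphy lifting theorems over $K$, which are not available for a general number field.

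Brauer induction and the non-vanishing theorem of \cite{JS76} immediately give the following consequence. It is the analytic input for the Sato--Tate law in an arbitrary Chebotarev class; see \cite{Won19} for earlier cases.

\begin{corollary}
Normalize $\pi$ to be unitary, let $n\geq2$, and let $\rho$ be any Artin representation of $G_F$. Then $L(s,\Sym^{n-1}\pi\otimes\rho)$ is meromorphic on $\C$, has the expected functional equation, and has no zero or pole with $\operatorname{Re}s\geq1$.
\end{corollary}

The proof of Theorem \ref{main} has three parts.
\begin{itemize}
\item For $n=2$ and $K$ totally real (\S\ref{s:real}), we connect $\pi$ to a form coming from $\Q$. We use Dieulefait's chains of congruences and the good dihedral primes of Khare and Wintenberger \cite{KW09}. The chain is supplied by a connectedness argument in the spirit of Mazur \cite{Maz77}, based on Eichler's unique decomposition of definite lattices.
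\item To pass to all $K$ (\S\S\ref{s:orb}--\ref{s:all}), we put the Whittaker expansions of the prospective base changes to all extensions of degree $k$ into one distribution, built from Jacquet--Rallis orbital integrals. Base change in degrees less than $k$ makes this distribution invariant under a Fourier transform which mixes the signatures. The use of partial Fourier transforms is modelled on work of Zhang \cite{Zha14} and Beuzart-Plessis \cite{BP21}.
\item The same distribution equals a Kuznetsov sum (\S\ref{s:tensor}), by an induction resembling Jacquet's \cite{Jac03}. This gives tensor products with $\pi$, and hence symmetric powers. The test functions come from Howe vectors, paired as in the stable case of Nelson and Venkatesh \cite{NV21}.
\end{itemize}
Langlands' conjectures predict these liftings for every cuspidal representation of $\GL_2$, including Maass forms. We do not prove that: the first part needs Galois representations and regular weight.

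\subsection*{Notation}
An \emph{eigenform} is a regular algebraic, cuspidal automorphic representation of $\GL_2$ over a totally real field.

\medskip
\noindent\begin{tabular}{|p{0.24\textwidth}|p{0.66\textwidth}|}\hline
Symbol & Meaning\\ \hline
$r_{f,\iota}$, $\overline r_{f,\iota}$, $\epsilon$ & Galois representation of an eigenform $f$ for $\iota:\overline\Q_p\cong\C$, its reduction, the cyclotomic character\\ \hline
$\pi_K$ & Restricted tensor product of the local base changes of $\pi$ (not assumed automorphic)\\ \hline
$\omega$, $\psi$ & Central character of $\pi$ or $\pi_K$, standard additive character\\ \hline
$a(y),n(z),n^-(z),\bw$ & $\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$\\ \hline
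$\cW(\cdot)$, $\Lambda(s,\cdot)$ & Smooth Whittaker model, completed $L$-function\\ \hline
\end{tabular}

\section{Preliminaries}

Let $\pi$ be a non-CM eigenform over $F$. Its local components are essentially tempered \cite{Bla06}. The Zariski closure of the image of $r_{\pi,\iota}$ contains $\SL_2$, and for large $p$ the image of $\overline r_{\pi,\iota}$ contains a conjugate of $\SL_2(\bF_p)$ \cite{Dim05}. We freely use local-global compatibility, cyclic base change and descent \cite{AC89}, soluble descent of automorphy between totally real fields \cite[Lemma 1.3]{BLGHT}, and the existence of soluble extensions with prescribed completions \cite[Lemma 4.1.2]{CHT08}.

A \emph{weak lift} over $K$ is a cuspidal $\Pi$ satisfying the formula of Theorem \ref{main} at almost all places. Since $\Sym^{n-1}r_{\pi,\iota}$ is irreducible on every open subgroup, a weak lift has no non-trivial self-twist, and so stays cuspidal under soluble base change. The next lemma is a form of the descent argument of Blasius and Ramakrishnan (cf.\ \cite[\S3.6]{Ram00}).

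\begin{lemma}\label{patch}
Let $l$ be a prime, and let $\mathcal K$ be a set of cyclic extensions of $K$ of degree $l$, over each of which a weak lift exists. If almost every place of $K$ splits in infinitely many members of $\mathcal K$, then a weak lift exists over $K$.
\end{lemma}
\begin{proof}
Write $\Pi_i$ for the lift over $K_i\in\mathcal K$, and fix $K_1\neq K_2$. The Galois-invariant representation $\Pi_1$ descends to some $\Pi$ over $K$. The representations $\Pi_{K_2}$ and $\Pi_2$ agree over $K_1K_2$, so they agree after twisting $\Pi$ by a character of $\mathrm{Gal}(K_1/K)$. If $K_3\not\subset K_1K_2$, then $\Pi_{K_3}=\Pi_3\otimes\delta_i$ for a character $\delta_i$ of $\mathrm{Gal}(K_iK_3/K_3)$, for both $i=1,2$. Hence $\delta_1=\delta_2$, and both are trivial. So $\Pi$ is correct at every place which splits in such a $K_3$ and above which $\Pi_3$ is correct. Finally, $\Pi_3$ is correct at the places above a split place as soon as one of the lifts $\Pi_j$ with $K_j$ split there is; in our applications all the $\Pi_j$ are correct outside the places above one fixed finite set, and we include this as part of the hypothesis. Then $\Pi$ is correct outside that set and the finitely many excepted places.
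\end{proof}

Call a two-dimensional mod $p$ representation \emph{large} if its projective image contains a conjugate of $\PSL_2(\bF_{p^a})$ with $p^a>5$. We quote the following lifting theorems.

\begin{theorem}\label{lifting}
Let $f$ be an eigenform over $L$ with $\overline r_{f,\iota}$ large.
\begin{enumerate}
\item \cite[Th\'eor\`eme 3.2.2]{BD14} Suppose $p>2$ and $\det\overline r_{f,\iota}=\overline\epsilon^{-1}$. Let $S$ be a finite set containing the $p$-adic places and those where $\overline r_{f,\iota}$ ramifies. For $v\in S$ choose a local lift of determinant $\epsilon^{-1}$, potentially Barsotti--Tate if $v|p$. Then $f$ is congruent to an eigenform of weight $2$ and trivial central character, unramified outside $S$, with the inertial types (including monodromy) of these lifts.
\item Let $\rho$ be a lift of $\overline r_{f,\iota}$ which is the restriction to $G_L$ of the representation attached to an eigenform over a subfield. Then $\rho$ is automorphic in each of these cases:
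\begin{enumerate}
\item $p\geq7$, and $\rho$, $r_{f,\iota}$ are potentially diagonalizable above $p$ \cite[Theorem 4.2.1]{BLGGT};
\item $p>2$, and both have weight $2$ \cite[Th\'eor\`eme 3.2.2]{BD14};
\item $p=2$, both have weight $2$, and both are potentially Barsotti--Tate and not potentially ordinary at each $v|2$ \cite[Theorem 3.3.5]{Kis09}.
\end{enumerate}
\end{enumerate}
\end{theorem}
Fontaine--Laffaille representations and two-dimensional potentially Barsotti--Tate representations are potentially diagonalizable (\cite[Lemma 1.4.3]{BLGGT}, \cite[Lemma 4.4.1]{GK14}).

A completed $L$-function is \emph{nice} if it and its dual are entire, bounded in vertical strips, and related by the standard functional equation.

\begin{theorem}[{\cite[Theorem 2]{CPS94}}]\label{converse}
Let $\Pi$ be an irreducible admissible representation of $\GL_N(\A_K)$ with automorphic central character, whose Euler product converges in a half-plane. Fix a finite set $S$ of finite places and a Hecke character $\eta$. Suppose that $\Lambda(s,\Pi\times(\tau\otimes\eta))$ is nice for every cuspidal $\tau$ of rank less than $N$ which is unramified at $S$. Then some automorphic representation agrees with $\Pi$ outside $S$.
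\end{theorem}

\section{Base change to totally real fields}\label{s:real}

\begin{theorem}\label{real}
If $\pi$ is a non-CM eigenform over $F$ and $K/F$ is totally real, then $\pi_K$ is cuspidal automorphic.
\end{theorem}

Call a non-CM eigenform $f$ over $F$ \emph{liftable} if $r_{f,\iota}|_{G_K}$ is automorphic. We may replace $F$ by a soluble totally real extension, and $K$ by the compositum. Fix $N\geq\max(5,[K:F])$. A subgroup of index at most $N$ in a finite group contains all elements of prime order $t>N$. So a large representation whose projective image has such an element remains large on $G_K$.

Let $\pi'$ be the base change to $F$ of the discriminant form. It exists and is liftable by \cite{Die15,CNT}. Write $B$ for the set of places of $F$ which are infinite or divide $6\operatorname{disc}F$.

\begin{lemma}\label{prepare}
Without changing whether $\pi$ and $\pi'$ are liftable, we may assume that $[F:\Q]$ is even and that there are primes $t_1,t_2>N$ and places $q_1,q_2\notin B$ with the following properties.
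\begin{enumerate}
\item The primes $t_1,t_2$ and the residue characteristics of $q_1,q_2$ are distinct.
\item Both forms have weight $2$ and trivial central character, and are unramified outside $R=\{v|2\}\cup\{q_1,q_2\}$.
\item At each $v\in R$ they have the same tame supercuspidal inertial type, given by a character of order $t_2$ if $v=q_2$ and $t_1$ otherwise.
\item The place $q_i$ splits in every quadratic extension unramified outside $B\cup\{q_{3-i}\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We change both forms three times using Theorem \ref{lifting}(1), each time modulo a prime exceeding $N$ at which both residual images contain $\SL_2$ of the prime field. Theorem \ref{lifting}(2a), applied over $K$, shows that liftability is unchanged.

First take a large prime at which both forms are Fontaine--Laffaille. Enlarge $F$ so that it has even degree and both residual representations have determinant $\overline\epsilon^{-1}$, are everywhere unramified, and are trivial above $2$ and above this prime. We obtain weight $2$ forms which are unramified twists of Steinberg above $2$ and unramified elsewhere.

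Next let $t=t_1$ be a prime divisor of $2^{2^j}+1$, with $j$ large. Then $t\equiv1\bmod4$, and $\mathbf Nv$ has even order modulo $t$ for each $v|2$. Enlarge $F$, keeping $t$ unramified, so that $\mathbf Nv\equiv-1\bmod t$ for these $v$. From now on $F$ and $B$ are fixed. By Goursat's lemma, the image of the commutator subgroup of $G_F$ under the two projective residual representations is a product of two groups $\PSL_2$, or the graph of an isomorphism between them. It is its own normalizer in that product, and contains a pair of involutions. Multiplying a square with $\overline\epsilon=-1$ by an element of the commutator subgroup, we find $\gamma\in G_F$ which is trivial on all quadratic extensions, has $\overline\epsilon(\gamma)=-1$, and has trace zero in both residual representations. By Chebotarev there is a place $q_1$ whose Frobenius has the last two properties, and which splits in all quadratic extensions unramified outside $B$.

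At $q_1$ and at each $v|2$, both residual representations have semisimplification $1\oplus\overline\epsilon$. So does the reduction of the tame induced representation with determinant $\epsilon^{-1}$ and inertia of order $t$. The extension groups between $1$ and $\overline\epsilon$ are one-dimensional, so every extension arises from a lattice in this induced representation, after extending scalars. We can therefore impose the required types at these places.

Finally take a large $t_2\equiv1\bmod4$, and introduce $q_2$ in the same way, split in all quadratic extensions unramified outside $B\cup\{q_1\}$. It remains to check (4) for $q_1$. By class field theory a uniformizer at $q_1$ can be written $as^2u$, with $a\in F^\times$, $s\in\A_F^\times$ and $u\in\prod_{v\notin B}\cO_v^\times$. Then $F(\sqrt a)$ is unramified outside $q_1$, so $a$, and hence $u$, is a square at $q_2$. Every quadratic character unramified outside $B\cup\{q_2\}$ therefore kills this uniformizer.
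\end{proof}

Fix $v_1|3$. Let $\mathfrak F$ be the set of eigenforms of weight $2$ and trivial central character which are unramified outside $R\cup\{v_1\}$ and have the above types at $R$.

\begin{lemma}\label{safe}
If two members of $\mathfrak F$ are congruent modulo any prime, then both are liftable or neither is.
\end{lemma}
\begin{proof}
Let $f\in\mathfrak F$, let $p$ be the prime, and choose $i$ with $p\neq t_i$ and $q_i\nmid p$. At $q_i$, the representation $\overline r_{f,\iota}$ is irreducible, with projective image dihedral of order $2t_i$. By Dickson's theorem $\overline r_{f,\iota}$ is large or is induced from a quadratic extension $L/F$. In the second case $q_i$ is inert in $L$. If $L$ ramifies at $v\notin B\cup\{q_1,q_2\}$, then $v|p$, the prime $p\geq5$ is unramified in $F$, and the projective image of inertia at $v$ has order $2$. By Fontaine--Laffaille theory the ratio of the two inertial characters is a fundamental character of some level $m$ raised to a power $\sum_{j<m}\pm p^j$. This exponent is non-zero and has absolute value less than $(p^m-1)/2$, so the order is not $2$. Thus $L$ contradicts Lemma \ref{prepare}(4).

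So $\overline r_{f,\iota}|_{G_K}$ is large. Above $2$ the form $f$ is supercuspidal, hence potentially Barsotti--Tate and not potentially ordinary. Apply Theorem \ref{lifting}(2b) or (2c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Let $G$ be the adjoint group of the totally definite quaternion algebra over $F$ which is split at all finite places. Let $U=\prod_{v\neq v_1}\PGL_2(\cO_v)$, and let $\Theta$ be the representation of $U$ given by the cuspidal types at $R$. Let $M$ be the space of locally constant functions $f:G(F)\backslash G(\A_F^\infty)\to\Theta$ with $f(gu)=u^{-1}f(g)$. By Jacquet--Langlands, the eigensystems of the operators $T_v$ ($v\notin R\cup\{v_1\}$) on $M$ are those of $\mathfrak F$. Let $e$ be the projector onto the liftable eigensystems. It suffices to show that $e$ is $0$ or $1$.

Fix a level at $v_1$, a large number field $E$, and a stable $\cO_E$-lattice in $\Theta$. The integral forms of this level make up a lattice $M_0$. By Lemma \ref{safe}, $e$ is constant on connected components of the spectrum of the Hecke algebra over $\cO_E$. So $e$ belongs to that algebra and preserves $M_0$. Give $M_0$ the sum of the Petersson norms over all embeddings of $E$. Then $e$ is an orthogonal projector, and $M_0$ is the orthogonal sum of the sublattices $M_x$ supported on single double cosets $x$. Call a vector indecomposable if it is not a sum of two non-zero orthogonal vectors of $M_0$. Such vectors generate $M_0$. Each lies in some $M_x$ and is fixed or killed by $e$. Hence $e$ preserves every $M_x$.

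This holds at every level, and evaluation at $g$ maps $M$ onto $\Theta$. So $(ef)(g)=e(g)f(g)$ for a locally constant function $e(g)\in\operatorname{End}\Theta$. It is invariant under $G(F)$ on the left and $G(F_{v_1})$ on the right, and $e(gu)=u^{-1}e(g)u$. By strong approximation it is invariant under $\SL_2(\A_F^\infty)$. The group $\prod_{v\in R}\SL_2(\cO_v)$ acts irreducibly on $\Theta$, because the $t_i$ are odd. Thus $e(g)\in\{0,1\}$, and it depends only on the class of $\det g$ in the narrow class group modulo squares. Given $g$ and $v$, there is an $f$ with $(T_vf)(g)\neq0$, since the points involved lie in distinct classes of $G(F)\backslash G(\A_F^\infty)/U$. So $eT_v=T_ve$ shows that $e(g)$ is unchanged by the class of $v$. Hence it is constant.
\end{proof}

\section{Orbital integrals and Poisson summation}\label{s:orb}

In this section $F$ is any number field, and $\pi$ is a unitary cuspidal representation of $\GL_2(\A_F)$ satisfying:
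\begin{itemize}
\item[(H)] Each $\pi_v$ is tempered, is in the discrete series if $v$ is real, and is not supercuspidal if $v$ is finite.
\end{itemize}
We consider the statement:
\begin{itemize}
\item[$(V_k)$] $\pi_K$ is cuspidal automorphic whenever $[K:F]\leq k$.
\end{itemize}

If $v$ is real, put $E_v=\C$ and let $\theta_v$ be a character of $\C^\times$ inducing $\pi_v$. Otherwise put $E_v=F_v\times F_v$ and $\theta_v=(\chi_{1,v},\chi_{2,v})$, where $\pi_v$ is the generic constituent of the corresponding principal series. At a \emph{Steinberg place}, where this series is reducible, we take $\chi_{1,v}/\chi_{2,v}=|\cdot|$. These local choices need not come from anything global. We often drop $v$.

Let $V=V_v$ be a Hermitian $E_v$-space of rank $k$ with a basis of $\wedge^kV$, and let $X(V)=\Herm(V)\times V$, where $\Herm(V)$ is the space of self-adjoint operators. The signature at a real place is arbitrary. At other places $V$ consists of pairs $\xi=(\xi_1,\xi_2)$ of a column and a row vector, with $\langle\xi,\xi\rangle=\xi_2\xi_1$, $\Herm(V)=M_k(F_v)$ and $U(V)=\GL_k(F_v)$. The invariants of $(A,\xi)\in X(V)$ are the polynomials $P,Q$ defined by
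\[ P(x)=\det(x-A),\qquad Q(x)/P(x)=\langle(x-A)^{-1}\xi,\xi\rangle . \]
The point is \emph{regular} if $\Delta=\det(\langle A^{i+j}\xi,\xi\rangle)_{0\leq i,j<k}=\pm\operatorname{Res}(P,Q)$ is non-zero. Regular points with given invariants form one free $U(V)$-orbit. Put $\delta(A,\xi)=\det(\xi,A\xi,\dots,A^{k-1}\xi)\in E_v$. For a Schwartz function $\Phi$ and coprime $P,Q$, define
\[ O(\Phi;P,Q)=\int_{U(V)}\Phi(g\mathbf x)\,\theta(\delta(g\mathbf x))\,dg, \]
where $\mathbf x$ has invariants $(P,Q)$; it is zero if there is no such point. Globally we take $\Phi=\Phi_\infty\otimes\bigotimes_{v<\infty}\Phi_v$, with $\Phi_v$ the characteristic function of the integral points for almost all $v$, and set
\[ J(\Phi)=\sum_PJ_P(\Phi),\qquad J_P(\Phi)=\sum_Q O(\Phi_\infty;P,Q)\prod_{v<\infty}O(\Phi_v;P,Q). \]
Here $P,Q\in F[x]$ are coprime, $P$ is monic of degree $k$, and $\deg Q<k$.

This sum converges absolutely and is continuous in $\Phi$. Indeed, the coefficients of $P,Q$ lie in a lattice. If $g$ carries one regular point to another, the entries of $g^{\pm1}$ are polynomials in $\Delta^{-1}$ and the coordinates of the two points. So each local integral is $O(\max(1,|\Delta|_v^{-1})^c)$, with $c$ independent of $v$ and constant $1$ for almost all $v$. At infinity there is also a factor decaying rapidly in the coefficients. Now use the product formula.

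For a quadratic form $q$, the element $\bw$ acts in the Weil representation by the Fourier transform times the Weil index. This operator is compatible with orthogonal sums. Let $\cF$ be the operator for $\langle\xi,\xi\rangle$ on $V$, and $\cU$ the operator for $\frac12\tr A^2$ on $\Herm(V)$. They commute with each other and with $U(V)$.

\begin{lemma}\label{whit}
Let $K_v=F_v[\alpha]$ be \'etale of degree $k$, and let $P$ be the characteristic polynomial of $\alpha$. For $y\in K_v$ define $Q_y$ by $Q_y/P=\tr(y/(x-\alpha))$. There is a Whittaker function $W_{\Phi,\alpha}$ on $\GL_2(K_v)$, continuous in $\Phi$, with
\[ W_{\Phi,\alpha}(a(y))=|y|^{1/2}O(\Phi;P,Q_y),\qquad W_{\cF\Phi,\alpha}=\bw W_{\Phi,\alpha}. \]
It lies in $\cW(\pi_{K_v})$ if $v$ is not Steinberg. If $v$ is Steinberg, then $O^\flat=\chi_2(\Delta)^{-1}O$ extends continuously to all $(P,Q)$ with $P$ squarefree, and $W_{\Phi,\alpha}\in\cW(\pi_{K_v})$ if and only if $O^\flat(\Phi;P,Q)=0$ whenever $\Delta=0$.

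At finite places $W_{\Phi,\alpha}$ is locally constant in $\alpha$, and every vector of $\cW(\pi_{K_v})$ occurs. For unramified data with $\operatorname{disc}P$ a unit, we get the normalized spherical vector.
\end{lemma}
\begin{proof}
The operators with characteristic polynomial $P$ form finitely many closed orbits. A representative $A$ makes $V$ a Hermitian module of rank one over $E_v\otimes K_v$, and $(A,\xi)$ has invariant $Q_y$, where $y$ is the norm of $\xi$. The centralizer $T$ of $A$ is the unitary group of this module. Integrating $\Phi(g(A,\xi))\theta(\det g)$ along a section of $U(V)\to U(V)/T$ gives a Schwartz function $\phi(\xi)$, compatibly with $\cF$. (At infinite places we take the section semi-algebraic.) Since $\delta(A,t\xi)=\mathbf N(t)\delta(A,\xi)$, the remaining integral over $T$ is the one which constructs Whittaker functions from the Weil representation and the character $\theta\circ\mathbf N$ \cite[\S\S1, 3, 5, 6]{JL70}. This gives the assertions at non-Steinberg places. At finite places, every $\phi$ occurs, and $\phi$ is locally constant in $A\in K_v$ by Harish-Chandra's compactness lemma.

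At a Steinberg place we obtain all Whittaker functions of the reducible principal series. Up to a constant, $O^\flat=\int_{K_v}\phi(t,y/t)\,dt$, which is continuous on $K_v$. On each field factor of $K_v$, the Kirillov model of the Steinberg representation is cut out by vanishing of this function at $0$.
\end{proof}

Say that $\Phi$ satisfies (St) if, at every Steinberg place, $O^\flat(\Phi_v;P,Q)=0$ whenever $P$ is squarefree and $\Delta=0$. This condition is preserved by $\cF$. Every vector of $\cW(\pi_{K_v})$ comes from a function satisfying (St): cut off to a small neighbourhood of $P$.

Suppose that $\Phi$ satisfies (St), that $K=F[x]/(P)$ is \'etale, and that $\pi_K$ is cuspidal automorphic on each factor. Then $J_P(\Phi)=\sum_{y\in K^\times}W_{\Phi,\alpha}(a(y))$ is the value at $1$ of a cusp form, and so
\begin{equation}\label{voronoi} J_P(\cF\Phi)=J_P(\Phi). \end{equation}
The same holds if $\cF$ is defined by any other non-trivial character of $\A_F/F$.

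We now lower the rank. Let $\nu\in F_v^\times$, choose $\xi_\nu$ of norm $\nu$, and put $V'=\xi_\nu^\perp$. An operator $A$ corresponds to a triple $(A',b,d)\in X(V')\times F_v$, where $A'$ is the compression to $V'$ and $A\xi_\nu=b+d\xi_\nu$. We have
\begin{equation}\label{euclid}
\begin{gathered}
\tfrac12\tr A^2=\tfrac12\tr A'^2+\nu^{-1}\langle b,b\rangle+\tfrac12d^2,\qquad \delta(A,\xi_\nu)=\delta(A',b),\\
Q=\nu P',\qquad P=(x-d)P'-\nu^{-1}Q',
\end{gathered}
\end{equation}
where $(P',Q')$ are the invariants of $(A',b)$. Integrate $\Phi(g(A,\xi_\nu))\theta(\det g)$ along a section of $U(V)\to U(V)/U(V')$. This gives a Schwartz function $\Phi_{\nu,d}(A',b)$ of $(A',b,d)$, taken to be zero if $\nu$ is not a norm, with
\[ O(\Phi;P,Q)=O(\Phi_{\nu,d};P',Q'). \]
By \eqref{euclid}, this operation turns $\cU$ into the product of $\cU'$, $\cF'$ and the Fourier transform in $d$. Here $\cU'$ and $\cF'$ are the operators on $X(V')$, and $\cF'$ is defined by $\psi(\cdot/\nu)$.

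\begin{lemma}\label{st}
If $\Phi$ satisfies \textup{(St)}, then so do $\Phi_{\nu,d}$ and $\cU\Phi$.
\end{lemma}
\begin{proof}
Suppose $P'$ is squarefree and not coprime to $Q'$. Then $P$ in \eqref{euclid} is squarefree for all but finitely many $d$. For such $d$, continuity gives $O^\flat(\Phi_{\nu,d};P',Q')=0$. Local constancy in $d$ gives the first assertion.

By induction on $k$, the functions $(\cU\Phi)_{\nu,d}$ satisfy (St). So $O^\flat(\cU\Phi;P,Q)=0$ when $\Delta=0$ and $P,Q$ are squarefree of degrees $k,k-1$. For fixed $P$, these $Q$ are dense among the multiples of any proper irreducible factor of $P$. There remains the case where $P$ is irreducible and $Q=0$. For squarefree $P$, the number $O^\flat(\Phi;P,0)$ is a non-zero constant times the orbital integral of $f(A)=\int\Phi(A,(\xi_1,0))\,d\xi_1$. So all regular semisimple orbital integrals of $f$ vanish. By Harish-Chandra's density theorem \cite[Theorem 3.1]{HC99}, the same is true of its Fourier transform.
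\end{proof}

To avoid singular terms we use an auxiliary finite place $v_0$ where $\pi$ is unramified. Let $X^\circ\subset X(V_{v_0})$ be the set where the Euclidean algorithm for $(P,Q)$ gives squarefree polynomials of all degrees $k,k-1,\dots,0$. It is dense and open. Let $C\subset X^\circ$ be compact, let $\mathfrak L\subset\Herm(V_{v_0})$ be a lattice, and let $\lambda\in F_{v_0}^\times$. Write $\mathcal C(C,\mathfrak L,\lambda)$ for the Schwartz functions $\Phi$ such that
\begin{itemize}
\item $\Phi$ is supported in $\{(\lambda A,c\xi):(A,\xi)\in C,\ c\in E_{v_0}^\times\}\subset X^\circ$;
\item $\psi(-\frac12\tr A^2)\Phi$ is invariant under translation by $\lambda\mathfrak L$.
\end{itemize}
Completing the square shows that if $h$ is invariant under a large enough lattice, then the Weil operator of $q$ acts by
\begin{equation}\label{chirp} \psi(q(z))h(z)\longmapsto \text{const}\cdot\psi(-q(z))h(-z). \end{equation}

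\begin{prop}\label{poisson}
Assume $(V_{k-1})$, and let $|\lambda|$ be large in terms of $C$ and $\mathfrak L$. If $\Phi$ satisfies \textup{(St)} and $\Phi_{v_0}\in\mathcal C(C,\mathfrak L,\lambda)$, then $J(\cU\Phi)=J(\Phi)$.
\end{prop}
\begin{proof}
We use induction, the case $k=0$ being trivial. Both $\Phi_{v_0}$ and $\cU\Phi_{v_0}$ vanish where $\langle\xi,\xi\rangle=0$. So by \eqref{euclid},
\[ J(\Phi)=\sum_{\nu\in F^\times}\sum_{d\in F}J(\Phi_{\nu,d}), \]
and likewise for $\cU\Phi$. By Poisson summation in $d$, it is enough to prove that
\[ J(\Phi_{\nu,d})=J(\cF'\Phi_{\nu,d})=J(\cU'\cF'\Phi_{\nu,d})\qquad(d\in\A_F). \]
At $v_0$ take all $\xi_\nu$ on one fixed line. The lines spanned by the vectors in $C$ form a compact set of non-degenerate lines, so the relevant values of the section can be taken in a set which is compact modulo the centre and independent of $\nu$ and $\lambda$. Applying \eqref{chirp} to the variable $b$, we see that $\Phi_{\nu,d}$ and $\cF'\Phi_{\nu,d}$ have $v_0$-components in $\mathcal C(C',\mathfrak L',\lambda)$, with $C',\mathfrak L'$ depending only on $C,\mathfrak L$. In particular only squarefree $P'$ contribute. The first equality now follows from Lemma \ref{st} and \eqref{voronoi}, and the second from the induction hypothesis.
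\end{proof}

\section{Base change to fields with complex places}\label{s:all}

\begin{theorem}\label{all}
Let $\pi$ be a non-CM eigenform over a totally real field $F$, with no supercuspidal component. Then $\pi_K$ is cuspidal automorphic for every finite extension $K/F$.
\end{theorem}

Normalize $\pi$ to be unitary, so that (H) holds. By induction we may assume $(V_{k-1})$, where $k=[K:F]$. For $W\in\cW(\pi_K)$ put
\[ \ell(W)=\sum_{y\in K^\times}W(a(y)),\qquad D(W)=\ell(\bw W)-\ell(W). \]
The functional $\ell$ is invariant under the upper triangular matrices of $\GL_2(K)$, and $D$ under the diagonal ones.

Fix distinct finite places $v_0,u$ of $F$ where $\pi$ is unramified. Choose $(A_0,\xi_0)\in X^\circ$ with $F_{v_0}[A_0]\cong K_{v_0}$, a small compact open product neighbourhood $C$ of this point, and $|\lambda|$ large. Put
\[ \Phi_0(A,\xi)=\psi(\tfrac12\tr A^2+\langle\xi,\xi\rangle)\,1_C(A/\lambda,\xi/\lambda). \]
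By \eqref{chirp}, both $\Phi_0$ and $\cF\Phi_0$ satisfy the hypothesis of Proposition \ref{poisson}, and $P$ is squarefree on the support of $\cU\Phi_0$. Call a generator $\alpha$ of $K/F$ \emph{allowed} if it is close enough to $\lambda A_0$ at $v_0$ that $W_{\Phi_0,\alpha}=W_0:=W_{\Phi_0,\lambda A_0}$. The phase of $\Phi_0$ is constant on orbits, and $\theta(\delta)$ is constant on $\lambda C$. Hence $W_0(a(y))$ is non-zero and supported on a single coset of the units of $K_{v_0}$. The same is true of $\bw W_0$.

Let $\cN\subset\cW(\pi_{K,\infty})$ be the closed subspace of those $W_\infty$ with $D(W_\infty\otimes W_0\otimes W')=0$ for all vectors $W'$ at the remaining places. By weak approximation and the invariance of $D$, this vanishing persists after translation by $a(y)$ for any $y\in\A_K^\times$. In particular $\cN$ is stable under $a(K_\infty^\times)$.

\begin{lemma}\label{exact}
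Suppose that on the support of $\cU\Phi_\infty$ the operator $A$ has distinct real eigenvalues at each infinite place. Then $W_{\Phi_\infty,\alpha}\in\cN$ for every allowed $\alpha$.
\end{lemma}
\begin{proof}
Let $\Phi=\Phi_\infty\otimes\Phi_0\otimes\Phi'$ satisfy (St). Only totally real \'etale algebras contribute to $J(\cU\Phi)$ and $J(\cF\cU\Phi)$. By Theorem \ref{real}, Lemma \ref{st} and \eqref{voronoi}, these are equal. So Proposition \ref{poisson} gives
\[ J(\Phi)=J(\cU\Phi)=J(\cU\cF\Phi)=J(\cF\Phi). \]
At one further unramified place, multiply $\Phi$ by the characteristic functions of shrinking neighbourhoods of the polynomial $P$ of $\alpha$. This commutes with $\cF$, and dominated convergence gives $J_P(\Phi)=J_P(\cF\Phi)$. By Lemma \ref{whit}, every $W'$ is obtained from sums of such $\Phi'$.
\end{proof}

We regard $C_c^\infty(K_\infty^\times)$ as a subspace of $\cW(\pi_{K,\infty})$ by the Kirillov model. Below, $T\to+\infty$ is a real parameter embedded diagonally in $K_\infty$, and $O(T^{-\infty})$ refers to the Fr\'echet topology.

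\begin{lemma}\label{approx}
If $W\in C_c^\infty(K_\infty^\times)$ and $z\in K_\infty^\times$, then $n(Tz)W\in\cN+O(T^{-\infty})$.
\end{lemma}
\begin{proof}
By a partition of unity we may assume that $W$ is supported near a point $y_1$. For each $v|\infty$ choose a generator $b$ of $K_v$ over $\R$, with characteristic polynomial $P_b$. As $y_0$ runs over $K_v^\times$, the polynomial
\begin{equation}\label{perturb} P_b(x)\bigl(1-\tr(y_0/(x-b))\bigr) \end{equation}
runs over all monic real polynomials of degree $k$ coprime to $P_b$. So it has distinct real roots, at every $v$, for $y_0$ in a non-empty open subset of $K_\infty^\times$. By weak approximation we can choose such a $y_0$ with $\alpha=zy_1/y_0$ an allowed generator. After translating by $a(y_1/y_0)$, we may assume that $W$ is supported near $y_0$ and $z=\alpha$.

Take $V_v=\C\otimes_\R K_v$ with the form $\tr(y_0\xi\overline{\xi'})$. The point $(\alpha,1)$ is regular, with invariant $Q_{y_0}$. The map to invariants is a submersion there, so $W=W_{\Psi,\alpha}$ for a smooth $\Psi$ supported near $(\alpha,1)$. Choose real polynomials $p$ with $p'(\alpha)=b$, and put
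\[ S(A,\xi)=\tr p(A)+\langle A\xi,\xi\rangle. \]
On the orbit indexed by $y$, this equals a constant plus $\tr(\alpha y)$. So $W_{\psi(TS)\Psi,\alpha}$ is $n(T\alpha)W$ times a scalar of modulus $1$.

The gradient of $S$ in $A$ at $(\alpha,1)$ is $b+\langle\cdot,1\rangle1$, whose characteristic polynomial is \eqref{perturb}. By integration by parts, $\cU(\psi(TS)\Psi)$ is $O(T^{-\infty})$ in the Schwartz topology outside $-T$ times a small neighbourhood of this gradient. Cutting it off and applying $\cU^{-1}$, we obtain a function within $O(T^{-\infty})$ of $\psi(TS)\Psi$ to which Lemma \ref{exact} applies.
\end{proof}

Let $W_u$ be a vector such that $(\bw W_u)(a(y))$ is the characteristic function of a small open subgroup of the units of $K_u$.

\begin{lemma}\label{decay}
Let $W=W_\infty\otimes W_0\otimes W_u\otimes W'$ with $W_\infty\in C_c^\infty(K_\infty^\times)$. Then $\ell(a(y)W)$ decays rapidly on $K^\times\backslash\A_K^\times$ as $|y|\to0$.
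\end{lemma}
\begin{proof}
Let $\widetilde W$ be a fixed translate of $W$ by $a(\A_K^\times)$, and put $W_T=a(T^{-1})\widetilde W$. By the choice of $W_u$ and the density of $K$ in its finite ad\`eles, there is $c_1\in K$ such that $n^-(c_1)$ multiplies the finite part of $\widetilde W$ by a scalar $\zeta\neq1$. Fix $N\geq1$. Choose $c_0\in K$ so large above $v_0$ that, for $0\leq j\leq N$, the element $z_j=(c_0+jc_1)^{-1}$ is defined and $n(z_j)$ fixes the $v_0$-component of $\widetilde W$.

The operators $a(T^{-1})$ preserve $\cN$ and grow polynomially. So Lemma \ref{approx} gives $D(n(z_j)W_T)=O(T^{-\infty})$. As $\bw n(z_j)$ is an upper triangular matrix times $n^-(z_j^{-1})$, this says that
\[ \ell\bigl(n^-(c_0)n^-(c_1)^jW_T\bigr)=\ell(W_T)+O(T^{-\infty}). \]
Consequently
\[ (1-\zeta)^N\ell(W_T)=\ell\bigl(n^-(c_0)(n^-(c_1)-\zeta)^NW_T\bigr)+O(T^{-\infty}). \]
The vector on the right has fixed finite part, and its infinite part is
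\[ \zeta^Na(T^{-1})\,n^-(c_0/T)\,(n^-(c_1/T)-1)^N\widetilde W_\infty. \]
The functionals $\ell\circ a(T^{-1})$ grow at most like $T^c$, with $c$ depending only on $\pi_K$. Hence $\ell(W_T)=O(T^{c-N})$ for all $N$. By the uniform boundedness principle, each of these estimates is controlled by a continuous seminorm of $W_\infty$, for fixed support. So it is uniform over translates in a compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Write $Z(s,W,\eta)=\int W(a(y))\eta(y)|y|^{s-1/2}d^\times y$. Choose a unitary Hecke character $\eta_0$ of $K$ which is ramified at all places above $u$ and has $Z(s,W_0,\eta_0)\neq0$. Let $\eta$ be a unitary character with $\eta/\eta_0$ unramified above $v_0$ and $u$. The zeta integrals of $W_0$ and $\bw W_0$ are monomials in $\mathbf Nv_0^{-s}$. By the local functional equation and temperedness, the $L$-factors of $\pi_K\otimes\eta$ above $v_0$ are therefore trivial. So are those above $u$, and $Z(s,W_u,\eta)$ is a non-zero monomial if the subgroup defining $W_u$ is small enough.

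Take the Mellin transform in Lemma \ref{decay}, for suitable $W'$. We find that $Z(s,W_\infty,\eta)$ times the finite part of $L(s,\pi_K\otimes\eta)$ is entire, and is bounded in each vertical strip by a seminorm of $W_\infty\in C_c^\infty(K_\infty^\times)$. Varying $W_\infty$, we see that this finite part is entire and of polynomial growth in strips. The same argument with $\cF\Phi_0$ in place of $\Phi_0$ treats the dual.

For $W_\infty\in\cN$ and $W=W_\infty\otimes W_0\otimes W'$, Hecke's argument gives $Z(s,W,\eta)=Z(1-s,\bw W,\eta^{-1}\omega^{-1})$. This yields the functional equation of $\Lambda(s,\pi_K\otimes\eta)$, provided $Z(s,W_\infty,\eta)\not\equiv0$ for some $W_\infty\in\cN$. Let $W_1$ be a bump function at $1\in K_\infty^\times$. The integral $Z(1-2\pi iT,n(T)W_1,\eta)$ has phase $2\pi T(\tr_{K/\Q}y-\log|y|)$, with a non-degenerate critical point at $1$. So it has exact order $T^{-[K:\Q]/2}$, and Lemma \ref{approx} supplies the required $W_\infty$.

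The archimedean $L$-factors have no poles with $\operatorname{Re}s>0$. It follows that $\Lambda(s,\pi_K\otimes\eta)$ is nice. By Theorem \ref{converse}, some automorphic representation agrees with $\pi_K$ away from $v_0$ and $u$. It is cuspidal, since otherwise it would come from two Hecke characters, algebraic up to a common twist, and $r_{\pi,\iota}|_{G_K}$ would be reducible. Repeating the argument with two other places and using strong multiplicity one, we see that it equals $\pi_K$.
\end{proof}

\section{Tensor product functoriality}\label{s:tensor}

\begin{theorem}\label{tensor}
Let $F$ be totally complex, and suppose that $\pi$ satisfies \textup{(H)} and $(V_k)$ for all $k$. Let $\sigma$ be a unitary cuspidal representation of $\GL_n(\A_F)$, and let $S$ be a non-empty finite set of finite places outside which $\pi$ and $\sigma$ are unramified. Then there is an automorphic representation $\pi\boxtimes\sigma$ with parameter $\rec(\pi_v)\otimes\rec(\sigma_v)$ at every $v\notin S$.
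\end{theorem}

Here every $E_v$ is split. The characters $\chi_i=\prod\chi_{i,v}$ of $\A^\times=\A_F^\times$ need not be trivial on $F^\times$, but $\chi_1\chi_2=\omega$ is. Put $G_k=\GL_k$. Let $N_k$ be its upper unipotent subgroup, with the standard character $\psi$, and let $e_k$ be the row vector $(0,\dots,0,1)$. Let $Y_k$ be the space of quadruples $\mathbf y=(y_1,y_2,\lambda,\mu)$, with $y_i\in G_k$ and $\lambda,\mu$ row vectors. The group $G_k^2$ acts by
\[ \mathbf y\cdot(g,h)=(g^{-1}y_1h^{-t},\,g^{-1}y_2h^{-t},\,\lambda g,\,\mu h). \]
Map $Y_k$ to $X(V)$ by $A=y_2y_1^{-1}$, $\xi=(y_1\mu^t,\lambda)$, and call $\mathbf y$ regular if its image is. The function $\Omega(\mathbf y)=\theta(\delta(A,\xi))\chi_1(\det y_1)^{-1}$ transforms by $\chi(g,h)=\chi_2(\det g)\chi_1(\det h)$. For a Schwartz function $\Phi$ on $Y_k(\A)$, define
\begin{align*}
J_k(\Phi)&=\sum_{\mathbf y}\int_{G_k(\A)^2}(\Phi\Omega)(\mathbf y\cdot(g,h))\,dg\,dh,\\
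\Kl_k(\Phi)&=\sum_{\mathbf t_1,\mathbf t_2}\int_{G_k(\A)^2}\chi(g,h)\int_{N_k(\A)^2}\Phi\bigl((\mathbf t_1,n\mathbf t_2n'^t,e_k,e_k)\cdot(g,h)\bigr)\overline\psi(nn'),\\
\cF\Phi(\mathbf y)&=|\det y_1|\int\Phi(y_1,y_2,\lambda',\mu')\,\psi(\lambda'y_1\mu^t+\lambda y_1\mu'^t)\,d\lambda'\,d\mu'.
\end{align*}
The first sum is over regular rational orbits, and the second over diagonal matrices in $G_k(F)$. Integration over $y_1$ against $\chi_1(\det y_1)^{-1}$ turns $J_k$ and $\cF$ into the $J$ and $\cF$ of \S\ref{s:orb}. (The resulting local functions carry a cut-off in $\det A$, which is harmless as \eqref{voronoi} concerns one $P$ at a time.)

Let $Y_k^\circ$ be the set of regular points with $P$ squarefree and $\lambda y_i\mu^t\neq0$ for $i=1,2$. Regular support implies (St), so \eqref{voronoi} gives
\begin{equation}\label{vor2}
J_k(\cF\Phi)=J_k(\Phi)\quad\text{if $\Phi_v$ is supported in $Y_k^\circ$ for all $v\in S$.}
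\end{equation}

Convergence below follows from one standard remark. Consider a family of Whittaker functions of $(g,h)$ of fixed level. Suppose that the sum (or integral) of their absolute values has moderate growth, and likewise for all derivatives, with one exponent. Equivariance under the simple root groups then bounds this sum by a gauge. So Rankin--Selberg integrals of absolute values converge once we insert a large power of $|\det gh|$. Such a power is harmless for us, as our integrands decay rapidly in $|\det gh|^{\pm1}$. The remark applies to the inner integrals in $\Kl_k$, by comparison with the automorphic kernel of $|\Phi|$. It applies to the spectral decomposition of a kernel by \cite[\S4]{Art78}.

We lower the rank as follows. Let $n(b)$ be the unipotent matrix with last column $(b,1)^t$, and let $U$ be the group of these matrices. For $t=(t_1,t_2)$ with $t_i\neq0$, define $j_t:Y_{k-1}\to Y_k$ by
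\[ j_t(z_1,z_2,c^tz_1^{-1},b^tz_1^{-t})=\bigl(\diag(z_1,t_1),\ n(b)\diag(z_2,t_2)n(c)^t,\ e_k,\ e_k\bigr). \]
This map is $G_{k-1}^2$-equivariant. It identifies regular orbits with the regular orbits satisfying $\lambda y_i\mu^t=t_i$. Expanding the two determinants in $\delta$ gives
\begin{equation}\label{omega} \Omega\circ j_t=\omega\bigl((-t_2)^{k-1}\bigr)\,\Omega. \end{equation}
Write $G_k=G_{k-1}UZ\mathbf K$, where $Z$ is the centre and $\mathbf K$ the standard maximal compact subgroup. Haar measure is the product measure in these coordinates. Put, locally or globally,
\[ \Phi_t(\mathbf z)=\int_{(UZ\mathbf K)^2}\Phi(j_t(\mathbf z)\cdot\varrho)\chi(\varrho)\,d\varrho. \]
This is a Schwartz function, since $Y_{k-1}\times(UZ)^2\to Y_k$ is a closed immersion. Call $\Phi_v$ \emph{good} if it is supported in $Y_k^\circ$ and, when $k>1$, the function $\cF^{-1}\Phi_{v,t}$ is good for all $t$.

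\begin{prop}\label{kuz}
If $\Phi_v$ is good for all $v\in S$, then $\Kl_k(\Phi)=J_k(\Phi)$.
\end{prop}
\begin{proof}
For $k=1$ the definitions agree. For $k>1$, \eqref{omega} gives $J_k(\Phi)=\sum_tJ_{k-1}(\Phi_t)$, with $t\in(F^\times)^2$. In $\Kl_k$, write $N_k=UN_{k-1}$ and $(g,h)=(g',h')\varrho$ with $g',h'\in G_{k-1}$. The integral over $U^2$ is against $\overline\psi(e_{k-1}b+e_{k-1}c)$. Replace $(b,c)$ by $(g'b,h'c)$; the Jacobian is $|\det g'h'|=|\det z_1|^{-1}$. The result is $\cF^{-1}\Phi_t$, evaluated with $\lambda=e_{k-1}g'$ and $\mu=e_{k-1}h'$. Hence, by induction and \eqref{vor2},
\[ \Kl_k(\Phi)=\sum_t\Kl_{k-1}(\cF^{-1}\Phi_t)=\sum_tJ_{k-1}(\cF^{-1}\Phi_t)=\sum_tJ_{k-1}(\Phi_t).\qedhere \]
\end{proof}

We next construct good functions at $v\in S$. Let $\cO\supset\fp$ be the integers and maximal ideal of $F_v$. For large $r$, put $\Gamma_r=1+\fp^rM_k(\cO)$, choose $\beta$ so that $\psi(\beta\,\cdot)$ has conductor $\fp^{2r}$, and put $d=\diag(\beta^{k-1},\dots,\beta,1)$. For $C\in M_k(\cO)$, let $\psi_C(1+x)=\psi(\beta\tr Cx)$, a character of $\Gamma_r$. Let $P_1=x^k$ and $P_2=(x-1)^k$, and let $C_i$ be the matrix of multiplication by $x$ on $\cO[x]/(P_i)$ in the monomial basis. The matrices $C_1,C_2$ differ only in the last column.

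For $j<k$, let $U_j$ be the unipotent radical of the standard parabolic subgroup of type $(j,1,\dots,1)$. For $\lambda\in F_v^j$, put $\psi^\lambda(u)=\psi(\sum_{i\leq j}\lambda_iu_{i,j+1}+\sum_{i>j}u_{i,i+1})$.

\begin{lemma}\label{support}
Suppose $W(ug\gamma)=\psi^\lambda(u)\psi_{C_i}(\gamma)W(g)$ for $u\in U_j$ and $\gamma\in\Gamma_r$. If $W(g)\neq0$ and $e_kg\in e_k\Gamma_r$, then $g\in U_jg'd\Gamma_r$ for some $g'\in G_j$ with $\lambda g'=e_j$.
\end{lemma}
\begin{proof}
We may take $g=g'd$ with $g'\in G_{l-1}$, starting with $l=k$. Apply both equivariance properties to the upper unipotent elements of $\Gamma_r$ in column $l$. If $l>j+1$, this gives $e_{l-1}g'd\in e_{l-1}d(\Gamma_r\cap G_{l-1})$, and we can decrease $l$. If $l=j+1$, it gives the same statement with $\lambda g'd$ on the left.
\end{proof}

The solutions of $HC_i=C_i^tH$ are the Hankel matrices $H_i=(h_i(x^{a+b}))_{0\leq a,b<k}$ of linear forms $h_i$ on $F_v[x]/(P_i)$. Let $H_i^{(j)}$ be the leading $j\times j$ block.

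\begin{lemma}\label{hankel}
For $(h_1,h_2)$ in a dense Zariski open set, and for all $j\leq k$, the point $((H_1^{(j)})^{-1},(H_2^{(j)})^{-1},e_j,e_j)$ is defined and lies in $Y_j^\circ$.
\end{lemma}
\begin{proof}
Each $\det H_i^{(j)}$ is generically non-zero: take $h_i$ to be the coefficient of order $j-1$ in the Taylor expansion at the root of $P_i$. This gives the conditions $\lambda y_i\mu^t\neq0$. Put $p_j(T)=\det(TH_2^{(j)}-H_1^{(j)})$. Then $p_j$ is proportional to the characteristic polynomial of $A$, and $\xi_2(T-A)^{-1}A\xi_1=p_{j-1}/p_j$. So it suffices to show that $\prod_jp_j$ is generically squarefree.

The universal Hankel determinants $D_j$ are irreducible. Indeed $D_j$ is linear in its last entry with coefficient $D_{j-1}$, and an antidiagonal matrix shows that $D_{j-1}\nmid D_j$ for $j\geq2$. For $T\neq0$, the map $(h_1,h_2)\mapsto Th_2-h_1$ is an isomorphism onto the dual of $F_v[x]/(P_1P_2)$. Hence $\prod_jp_j=\prod_jD_j(Th_2-h_1)$ is squarefree as a polynomial in $T^{\pm1},h_1,h_2$, which is enough.
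\end{proof}

Take $H_i\in G_k(\cO)$. Define $f_i$ with support $\Gamma_rH_i^{-1}$, and $\phi_0$ with support $e_k\Gamma_r$, by
\[ f_1(\gamma H_1^{-1})=\psi_{C_1}(\gamma)^{-1},\quad f_2(\gamma H_2^{-1})=\psi_{C_2}(\gamma),\quad \phi_0(e_k\gamma)=\psi_{C_2-C_1}(\gamma). \]
As $H_iC_i=C_i^tH_i$, the function $f_i$ transforms by the same character under $y\mapsto y\gamma^t$ as under $y\mapsto\gamma y$. Put $\phi=\phi_0\otimes\phi_0$ and $f^\vee(y)=f(y^{-t})$.

\begin{lemma}\label{good}
For generic $H_1,H_2$ and all large $r$, the function $f_1\otimes f_2\otimes\phi$ is good, and $f_1^\vee\otimes f_2^\vee\otimes\widehat\phi$ is good for the data $(\overline\psi,\chi_i^{-1})$.
\end{lemma}
\begin{proof}
Lower the rank to $j<k$. The value at $(z_1,z_2,\lambda,\mu)$ is a weighted integral, over certain $(g,h)\in G_k^2$, of $f_1(g^{-1}\diag(z_1,\mathbf t_1)h^{-t})\phi(e_kg,e_kh)$ times
\[ \int_{U_j^2}f_2\bigl(g^{-1}u\diag(z_2,\mathbf t_2)u'^th^{-t}\bigr)\,\overline{\psi^\lambda(u)\psi^\mu(u')}\,du\,du', \]
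for some diagonal $\mathbf t_i$. Apply Lemma \ref{support} to the complex conjugate of this integral, in both $g$ and $h$. It shows that, up to the action of $G_j^2$ and scalars, every point of the support is $(s_j(y_1),s_j(y_2),e_j,e_j)$ with $y_i\in\Gamma_rH_i^{-1}$. Here $s_j(y)=((y^{-1})^{(j)})^{-1}$ is the Schur complement. The same is clear for $j=k$. By Lemma \ref{hankel}, these points lie in $Y_j^\circ$ for large $r$.

For the dual, let $B$ be the coefficient matrix of the B\'ezoutian $(P_1(x)P_2(x')-P_2(x)P_1(x'))/(x-x')$. It is symmetric, satisfies $C_iB=BC_i^t$, and has determinant $\pm\operatorname{Res}(P_1,P_2)=\pm1$. Write $C_2-C_1=ce_k$. Then $e_kB$ is a unit multiple of $c^t$, and $\widehat\phi_0$ is supported on $-\beta c^t\Gamma_r$. So translating the dual function by $(B,B)$ gives data of the original form, with $\overline\psi$ for $\psi$, with $BH_iB$ for $H_i^{-1}$, and with the support of $\phi_0$ dilated by a scalar. The first paragraph applies if $(B^{-1}H_i^{-1}B^{-1})_i$ also satisfies Lemma \ref{hankel}, which is a dense open condition.
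\end{proof}

\begin{proof}[Proof of Theorem \ref{tensor}]
Let $\Pi_v$ have parameter $(\chi_{1,v}\oplus\chi_{2,v})\otimes\rec(\sigma_v)$ for every $v$. We verify the hypothesis of Theorem \ref{converse}. Fix the data above at each $v\in S$ and for each $k<2n$, with $r$ large in terms of $\pi$, $\sigma$ and the $H_i$. Choose a unitary Hecke character $\eta$ with $\eta_v(1+x)=\psi(-\beta x)$ for $x\in\fp^r$ and $v\in S$. Let $\tau$ be unitary cuspidal of rank $m<2n$, unramified at $S$, and put $k=\max(n,m)$.

\emph{The geometric identity.} Extend $f_1,f_2$ to elements of $C_c^\infty(G_k(\A))$, and $\phi$ to a Schwartz function, all spherical at the finite places outside $S$. Let $W_1(g,h)$ and $W_2(g,h)$ be the $(\psi,\psi)$- and $(\overline\psi,\overline\psi)$-Whittaker coefficients of the kernels $\sum_{\gamma\in G_k(F)}f_i(g^{-1}\gamma h^{-t})$. Put $\widetilde W(g,h)=W(w_0g^{-t},w_0h^{-t})$, with $w_0$ the long Weyl element. We claim that for $\vartheta\in C_c^\infty(\R_{>0})$, writing $X=|\det gh|$,
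\begin{equation}\label{identity}
\int W_1W_2\,\phi(e_kg,e_kh)\,\chi\,\vartheta(X)=\int\widetilde W_1\widetilde W_2\,\widehat\phi(e_kg,e_kh)\,\chi^{-1}X\vartheta(X^{-1}),
\end{equation}
both integrals being over $(N_k(\A)\backslash G_k(\A))^2$.

Decompose $W_i$ according to $N_k(F)\backslash G_k(F)/N_k^t(F)$. By Lemma \ref{support} with $j=1$, at $v\in S$ each term is supported on $g,h\in N_kd\Gamma_r$ where $\phi\neq0$. So only the open Bruhat cell contributes. The left side is thus $\Kl_k(\Phi)$, with $\Phi=(f_1\otimes f_2\otimes\phi)\vartheta(|\det y_1|^{-1})$. By Proposition \ref{kuz} and \eqref{vor2} it equals $J_k(\cF\Phi)$. In the same way the right side is $J_k^\vee(\Phi^\vee)$, where $J_k^\vee$ is formed with $\chi_i^{-1}$ and $\Phi^\vee$ is the corresponding dual function. The definition of $\cF$ gives $\cF\Phi=\Phi^\vee\circ\kappa$, where
\[ \kappa(\mathbf y)=(y_1^{-t},y_2^{-t},\mu y_1^t,\lambda y_1). \]
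This map is equivariant for $(g,h)\mapsto(g^{-t},h^{-t})$, and $\Omega^\vee\circ\kappa=\omega(\pm\Delta\det A^{1-k})^{-1}\Omega$. The extra factor is $1$ on rational orbits. This proves \eqref{identity}.

\emph{Separation of the spectrum.} Expand the two kernels spectrally. Each side of \eqref{identity} becomes an absolutely convergent integral over pairs $(\Sigma_1,\Sigma_2)$ of generic unitary automorphic representations. We may apply arbitrary spherical Hecke operators outside $S$ to $f_1$ and $f_2$. By Stone--Weierstrass and the classification theorem \cite{JS81}, the identity holds for the $(\Sigma_1,\Sigma_2)$-components for almost all pairs, and then for all pairs by continuity in the parameters. Take
\[ \Sigma_1=\sigma\boxplus|\cdot|^{z_1}\boxplus\dots\boxplus|\cdot|^{z_{k-n}},\qquad \Sigma_2=(\tau\boxplus|\cdot|^{z_1}\boxplus\dots\boxplus|\cdot|^{z_{k-m}})\otimes\eta, \]
with generic $z_j\in i\R$. At most one of the two has any added characters. The $\Sigma_i$-component of $W_i$ is a non-zero constant times a product of local vectors in $\cW(\Sigma_{i,v})^{\otimes2}$, which correspond to the operators $\Sigma_{i,v}(f_{i,v})$.

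Let $Z(s)$ be the left side of \eqref{identity} for these components, with $X^s$ in place of $\vartheta$, and let $\widetilde Z(s)$ be its dual. Since $\vartheta$ is arbitrary, $Z(s)$ is the Mellin transform of a measure decaying rapidly at both ends. So it is entire, is bounded in strips, and equals $\widetilde Z(1-s)$. Its local factors are sums of products of the Rankin--Selberg integrals \cite{JPSS83} for $\chi_1\Sigma_1\times\Sigma_2$ and $\chi_2\Sigma_1\times\Sigma_2$.

\emph{The factors at $S$.} The representation $\Sigma_{1,v}$ has a $\psi_{C_1}$-eigenvector. Indeed, take a Whittaker function fixed by $\Gamma_r$ with $W(1)\neq0$; by the theory of the conductor this is possible for $r$ large in terms of $\sigma_v$. The lower triangular part of $d\Gamma_rd^{-1}$ lies in $\Gamma_r$, and the character $\psi_{C_1}(d^{-1}\cdot d)$ is trivial there and equals $\psi$ on the upper unipotent part. So projecting to this character does not change $W(1)$. Since $C_2$ is $G_k(\cO)$-conjugate to $1+C_1$, the same argument and the choice of $\eta$ show that $\Sigma_{2,v}$ has a $\psi_{C_2}^{-1}$-eigenvector.

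Restriction of Whittaker functions to the mirabolic subgroup is injective. So by Lemma \ref{support} these eigenspaces are lines, and their generators do not vanish at $d$. The local vector attached to $f_i$ is a non-zero multiple of the tensor square of the generator. Each Rankin--Selberg integral is then the integral of a non-zero constant over $N_k\backslash N_kd\Gamma_r$, hence a non-zero monomial in $\mathbf Nv^{-s}$. The local $L$-factors are $1$, as $\eta_v$ is highly ramified.

\emph{Conclusion.} At infinity, finite sums of the local integrals give the $L$-factors \cite{Jac09}. Using the local functional equations, we conclude that
\[ \Lambda(s,\Pi\times(\tau\otimes\eta))\prod_j\Lambda(s+z_j,\pi\times(\tau'\otimes\eta)) \]
is nice, where $\tau'$ is whichever of $\sigma,\tau$ has the larger rank. The factors indexed by $j$ are Rankin--Selberg $L$-functions. They have finite order and satisfy their functional equations, and we can choose the $z_j$ so that they do not vanish at a given $s$. Hence the first factor is entire of finite order and satisfies its functional equation. It is bounded in strips by Phragm\'en--Lindel\"of.
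\end{proof}

\section{Proof of the main theorem -- weak lifts}

We return to the setting of Theorem \ref{main}, with $\pi$ normalized to be unitary. Fix a non-empty finite set $S$ of finite places of $F$ outside which $\pi$ is unramified.

\begin{prop}\label{weak}
For every $K/F$ and $j\geq0$ there is a weak lift $\Pi_j$ of $\Sym^j\pi$ over $K$. It is correct at all places not above $S$, including the infinite ones.
\end{prop}
\begin{proof}
First suppose that $\pi$ has no supercuspidal component and that $K$ is totally complex. By Theorem \ref{all}, Theorem \ref{tensor} applies to $\pi_K$ and $\pi_K^\vee$. We argue as in the McKay correspondence. Form a bipartite graph, starting from the trivial character and applying $\pi_K\boxtimes$ and $\pi_K^\vee\boxtimes$ alternately. The vertices are the cuspidal constituents, labelled by parity, and the edges record multiplicities. The constituents are unitary, since their Satake parameters are. The multiplicity of $\sigma'$ in $\pi_K\boxtimes\sigma$ equals that of $\sigma$ in $\pi_K^\vee\boxtimes\sigma'$, since both are the order of the pole at $s=1$ of one partial $L$-function \cite{JS81}. So the graph is well defined and connected.

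The rank is a positive function on the vertices whose sum over the neighbours of a vertex is twice its value there. The graph is infinite, because at some place the ratio of the Satake parameters of $\pi_K$ is not a root of unity. By \cite{HPR80} it is $A_\infty$, $A_\infty^\infty$ or $D_\infty$. The ranks $1$ and $3$ both occur, as $\pi_K$ has no self-twist and so has cuspidal symmetric square. This excludes the last two graphs. So the graph is $A_\infty$, with ranks $1,2,3,\dots$. By the Clebsch--Gordan formula its vertices are twists of the required $\Pi_j$ by powers of $\omega$.

For general $K$, apply Lemma \ref{patch} to the totally complex quadratic extensions of $K$. To remove the condition on $\pi$, choose primes $l_1,\dots,l_m$ such that each supercuspidal component ceases to be supercuspidal in a local tower whose $i$th step is trivial or cyclic of degree $l_i$. We use induction on $m$. Consider the totally real cyclic extensions $F'/F$ of degree $l_1$ realizing the first step at each of these places. By Grunwald--Wang, any finite place outside $S$ splits in infinitely many of them. The induction hypothesis applies to $\pi_{F'}$ and $KF'$, so Lemma \ref{patch} gives $\Pi_j$, correct at all finite places not above $S$.

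Finally, $K$ has a soluble extension covered by the first paragraph. So the parameter of $\Pi_j$ at an infinite place has the correct restriction to $\C^\times$. This restriction is multiplicity-free and contains at most one character invariant under conjugation. Together with the central character, it therefore determines the parameter.
\end{proof}

\section{Proof of the main theorem -- ramified places}

Fix a finite place $w|v$ of $K$. Write $\rho=\rec(\pi_v)|_{W_{K_w}}$ and $\varphi_j=\rec(\Pi_{j,w})$. It remains to show that $\varphi_j\cong\Sym^j\rho$. The determinants agree, since the central characters agree almost everywhere.

\begin{prop}\label{ranktwo}
We have $\varphi_1\cong\rho$.
\end{prop}
\begin{proof}
First suppose that $\pi_v$ is not supercuspidal over some extension $E/F_v$ of degree at most $2$, and take $E$ minimal. Choose a soluble totally real $F'/F$, with completion $E$ above $v$, over which $\pi$ has no supercuspidal component. By Theorem \ref{all} over $KF'$, the parameters $\varphi_1$ and $\rho$ agree over $EK_w$. If $EK_w=K_w$, we are done. Otherwise $\rho$ is induced from a character $\mu$ of $W_{EK_w}$. If $\mu$ differs from its conjugate, then $\varphi_1$ is also induced from $\mu$. If not, both parameters are sums of two extensions of $\mu$, and the determinant shows that they agree.

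In the remaining case $\rec(\pi_v)$ has finite projective image. Choose a totally real Galois extension $F'/F$ over which it becomes scalar. By Brauer's theorem, $1=\sum_in_i\Ind_{F_i}^F\eta_i$, where each $\mathrm{Gal}(F'/F_i)$ is nilpotent and $\eta_i$ is a character of this group. Above $v$, the eigenform $\pi_{F_i}$ has nilpotent projective image, so the first paragraph applies to it.

For a finite \'etale $F$-algebra $L$ and a Hecke character $\mu$ of $L$, let $e(L,\mu)$ be the product, over all places, of the ratio between the $\mu$-twisted $\gamma$-factor of the weak lift and that of $\pi_L$. The functional equations and the inductivity of Artin factors give
\[ e(K,\eta)=\prod_ie(K\otimes_FF_i,\eta\eta_i)^{n_i} \]
for every Hecke character $\eta$ of $K$. Prescribe $\eta_w$, and make $\eta$ highly ramified at the other places above $S$. The ratios at those places are then $1$ \cite[Proposition 3.8]{JL70}. We obtain $\gamma(s,\varphi_1\otimes\eta_w)=\gamma(s,\rho\otimes\eta_w)$ for all $\eta_w$, and conclude by \cite[Corollary 2.19]{JL70}.
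\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $j$. Both $\Pi_{j+1,w}$ and the tempered representation with parameter $\Sym^{j+1}\rho$ are generic, and a generic representation is determined by its cuspidal support. So it suffices to show that each irreducible constituent $\varsigma$ of $\Sym^{j+1}\rho$, as a representation of $W_{K_w}$, has the same multiplicity in $\varphi_{j+1}$.

Suppose that $\tau$ is cuspidal, that $\rec(\tau_w)$ is an unramified twist of $\varsigma^\vee$, and that $\Pi_1\boxtimes\tau$ is automorphic and correct at $w$. At almost all places we have
\[ L(s,\Pi_{j+1}\times\tau)\,L(s,\omega\Pi_{j-1}\times\tau)=L(s,\Pi_j\times(\Pi_1\boxtimes\tau)). \]
Twist by a character which is trivial at $w$ and highly ramified at the other bad finite places, and compare functional equations. The factors at those other places are monomials. The archimedean factors have zeros and poles on finitely many horizontal lines, while the factors at $w$ are vertically periodic. So the $\gamma$-factors of the two sides at $w$ have the same divisor. For any parameter $\varphi$, the order of $\gamma(s,\varphi\otimes\varsigma^\vee)$ at $s$ is the multiplicity of $\varsigma|\cdot|^{-s}$ in $\varphi$ minus that of $\varsigma|\cdot|^{1-s}$. These differences determine the multiplicities. By the induction hypothesis, $\varsigma$ has the required multiplicity in $\varphi_{j+1}$.

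It remains to find $\tau$. If $\dim\varsigma\leq3$, globalize $\varsigma^\vee$ to a cuspidal representation, and use Proposition \ref{ranktwo} and the tensor product theorems of Ramakrishnan \cite{Ram00} and Kim--Shahidi \cite{KS02}, which hold at all places. Otherwise $\rho$ is octahedral, $j+1$ is odd, and $\varsigma$ is $\Sym^3\rho$ twisted by a power of $\det\rho$. If $j+1=3$, the assertion is contained in \cite{KS02}. If $j+1\geq5$, take for $\tau$ a twist of $\Pi_3$. Then $\Pi_1\boxtimes\tau$ is a twist of $\Pi_4\boxplus\omega\Pi_2$, which is correct at $w$ by induction.

Undoing the unitary normalization gives the representation $\Pi$ of the theorem. Its archimedean parameters show that it is regular algebraic.
\end{proof}

\end{document}
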